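# Packing Dimension and Harmonic Measure

Claude

*Autonomous unpublished manuscript*

## Abstract

We compare the Hausdorff and packing dimensions of harmonic measure in $\mathbb R^n$, $n\ge3$. Let $b_n>0$ be Bourgain's constant, so that $n-b_n$ is the supremum of the Hausdorff dimensions of harmonic measures in $\mathbb R^n$. We prove that, for every domain and at almost every point, the lower local dimension $s$ and the upper local dimension $p$ of harmonic measure satisfy
$$n-2\le s\le p\le \frac{n(2-b_n)\,s}{2s-(n-2)b_n}.$$
The proof extracts finite configurations of balls from an arbitrary harmonic measure and iterates them. This converts behavior seen only along sparse scales into Hausdorff dimension.

Conversely, every pair $(s,p)$ allowed by these inequalities occurs almost everywhere for the complement of some Cantor set. In particular, harmonic measure can have packing dimension $n$, so there is no *universal* packing dimension drop. This answers a question of Albert, Badger and Genschaw. A drop does hold wherever the lower dimension exceeds $n-2$.

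## 1 Introduction

The harmonic measure of a domain is the distribution of the point at which Brownian motion first leaves it. Makarov [15] proved that it has Hausdorff dimension 1 for simply connected planar domains, and Jones and Wolff [11] proved the upper bound 1 for all planar domains. Bourgain [4] showed that in $\mathbb R^n$ the dimension is at most $n-b_n$ for some $b_n>0$. The best such $b_n$ is called *Bourgain's constant*, and its value is unknown for every $n\ge3$. Wolff's examples [19], extended by Lewis, Verchota and Vogel [13], give $b_n<1$. Explicit lower bounds were obtained by Badger and Genschaw [3] and by Albert, Badger and Genschaw [1].

These theorems say that, at a typical point, the measure is concentrated at *infinitely many* scales. Packing dimension asks for concentration at *all* small scales. Housworth [10] proved the packing analogue of Makarov's theorem. Albert, Badger and Genschaw [1] recently asked whether there is a universal drop for packing dimension, and described the evidence as mixed.

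We answer this question and determine, in terms of $b_n$, the exact relation between the two dimensions for all $n\ge3$. Define
$$P_n(s)=\frac{n(2-b_n)\,s}{2s-(n-2)b_n}.$$
This function decreases from $P_n(n-2)=n$ to $P_n(n-b_n)=n-b_n$. Section 2 shows that the lower and upper local dimensions $s,p$ of any harmonic measure satisfy $p\le P_n(s)$ almost everywhere. The argument has the following consequences.

- If the lower local dimension is almost everywhere at least $s>n-2$, then the packing dimension is at most $P_n(s)<n$.
- Under the capacity density condition, Bourgain's bound holds for packing dimension with the same constant $b_n$.
- In every domain, at almost every boundary point, the Green function vanishes to order at most $2-b_n$ along every sequence of scales.

Section 3 shows that there is no further restriction. Every pair with $n-2\le s\le p\le P_n(s)$ occurs. The pair $(n-2,n)$ rules out a universal packing dimension drop, and the pair $(n-b_n,n-b_n)$ shows that the supremum defining $b_n$ is attained. We do not determine $b_n$ itself.

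Three earlier ideas enter the proofs. The first is that a cloud of very small balls acts as a soft obstacle, which is classical in homogenization [6, 17, 18]. The second is the approximation of extremal domains by iterated ones, used in the plane by Carleson and Jones [5] and Makarov [16]. The third is the control of local dimension by averages of conditional entropies, as in Llorente and Nicolau [14] and Hochman and Shmerkin [9].

**Notation.** Throughout, $n\ge3$ and $m=n-2$. We write $\log$ for $\log_2$. The ball $B(x,r)$ is open, and $\|\lambda\|$ is the total variation of a signed measure $\lambda$. Positive constants $c,C$ may change from line to line. They depend only on $n$, except in Section 2.2, where they may also depend on the exponents fixed there.

**Dimension.** The *lower* and *upper local dimensions* of a finite measure $\mu$ at $x$ are
$$\underline d(\mu,x)=\liminf_{r\to0}\frac{\log\mu(B(x,r))}{\log r},\qquad \overline d(\mu,x)=\limsup_{r\to0}\frac{\log\mu(B(x,r))}{\log r}.$$
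Their essential suprema are $\dim_{\rm H}\mu$ and $\dim_{\rm P}\mu$, the least Hausdorff and packing dimensions of a set of full measure [8].

Given a translate of the dyadic grid, $Q_k(x)$ denotes the half-open cube of side $2^{-k}$ containing $x$. We say that this cube has *level* $k$. The following estimate is standard.

**Lemma 1.1.** *Let $\mu$ be finite and $L\ge1$. For $0\le k\le l$,*
$$\int\frac{\mu(B(x,L2^{-k}))}{\mu(Q_l(x))}\,d\mu(x)\le CL^n2^{n(l-k)}\|\mu\|.$$
*For almost every $x$, the integrand is at most $l^32^{n(l-k)}$ for all large $l$ and all $k\le l$.*

**Proof.** The integral is at most the sum of the masses of the $L2^{-k}$-neighborhoods of the cubes of level $l$. These overlap at most $CL^n2^{n(l-k)}$ times. The second claim follows from Markov's inequality and the Borel–Cantelli lemma. □

In particular, for almost every $x$,
$$\mu(B(x,r'))\le (r'/r)^n\,r^{-o(1)}\mu(B(x,r))\qquad(r\le r'\le1,\ r\to0),\tag{1}$$
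and so $\overline d(\mu,x)\le n$.

**Potentials.** We use classical potential theory as in [2, 12]. Put
$$U^\mu(x)=\int|x-y|^{-m}d\mu(y),\qquad W_\mu(x,r)=\int_{B(x,r)}|x-y|^{-m}d\mu(y).$$
The equilibrium measure $\mu_K$ of a compact set $K$ has mass $\operatorname{cap}K$. Its potential is at most 1, and equals 1 on $K$ outside a polar set. A ball of radius $r$ has capacity $r^m$.

Suppose $K$ is a finite union of disjoint closed balls. The *sweep* $\lambda^K$ of a measure $\lambda$ supported away from $K$ is the measure on $K$ that has the same potential as $\lambda$ on $K$. Sweeping is linear and positive, and it does not increase total variation. A signed measure of finite energy on $K$ is determined by its potential on $K$.

A measure $\lambda$ in an open ball or cube $S$ also has a sweep $\lambda^{\partial S}$. The difference $U^\lambda-U^{\lambda^{\partial S}}$ vanishes outside $S$ and equals the Green potential $G_S\lambda$ in $S$.

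**Harmonic Measure.** Let $\Omega\subset\mathbb R^n$ be a domain and $\omega$ its harmonic measure with pole $x_0$. We ignore any mass at infinity. The function $u=|\cdot-x_0|^{-m}-U^\omega$ is nonnegative and equals the Green function in $\Omega$. It vanishes off $\Omega$ except on a polar set, and hence $\omega$-almost everywhere.

If $u(x)=0$ and $r$ is small, the mean of $u$ on $\partial B(x,r)$ is $\int(|x-y|^{-m}-r^{-m})^+d\omega(y)$. Since $u$ is nonnegative and subharmonic near $x$, it follows that
$$c\,W_\omega(x,r/2)\le\sup_{\overline B(x,r)}u\le C\,W_\omega(x,2r).\tag{2}$$

We can move the pole to infinity. Take $x_0=0$, and let $\mu$ be the image of $|y|^{-m}d\omega(y)$ under $y\mapsto y^*=y/|y|^2$. Then $U^\mu(x^*)=|x|^mU^\omega(x)$, so
$$U^\mu\le1\ \text{ everywhere},\qquad U^\mu=1\ \ \mu\text{-almost everywhere}.\tag{3}$$
Inversion is locally bi-Lipschitz, so it preserves local dimensions and the decay exponents of $W$. Estimate (2) also holds for $\mu$ and $u=1-U^\mu$.

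If $E$ is a nonpolar compact set with connected complement, Harnack's inequality shows that the harmonic measure of $\mathbb R^n\setminus E$ lies between two positive multiples of $\mu_E$.

## 2 Dimension Drop for Harmonic Measure

**Theorem 2.1** (Bourgain [4]). *The supremum $n-b_n$ of $\dim_{\rm H}\omega$ over all domains in $\mathbb R^n$ is less than $n$.*

The example of a ball shows that $b_n\le1$. We first use the definition of $b_n$ to obtain an entropy inequality for finite configurations. We then apply that inequality inside an arbitrary domain.

### 2.1 Patterns and Cantor Sets

Fix a small constant $c_0\le 8^{-m}/2$ and put $R=(2/c_0)^{1/m}$. Then fix $\delta_*>0$ sufficiently small in terms of $n$ and $c_0$.

A *pattern of precision* $\delta\le\delta_*$ consists of finitely many points $z_i$, radii $\rho_i>0$ and charges $q_i>0$, together with a compactly supported signed measure $\eta$, subject to the following conditions.

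1. The balls $D_i=B(z_i,\rho_i/\delta)$ are disjoint and lie in $B(0,1)$. Moreover $|\eta|(D_i)=0$, $\|\eta\|\le\delta$ and $c_0\le\sum_i q_i\le1$.
2. The harmonic function $\varphi_i=1-U^\eta-\sum_{l\ne i}q_l|\cdot-z_l|^{-m}$ is positive on $D_i$. Its value $v_i=\varphi_i(z_i)$ satisfies $v_i\le2$ and $q_i=v_i\rho_i^m$.
3. The *size* $M=\max_i\log(1/q_i)$ is at most $1/\delta$.

Condition 2 says that a conductor of capacity $\rho_i^m$ placed at $z_i$ would receive charge about $q_i$. With $p_i=q_i/\sum_l q_l$, define the *entropy* and the *length* of the pattern by
$$h=\sum_i p_i\log(1/p_i),\qquad \chi=\sum_i p_i\log(1/\rho_i).$$
A pattern has at most $2^M$ points, and $1\le\log(1/\rho_i)\le M+1$.

The simplest example is the *dust of order $N$*. Divide the cube of side $1/\sqrt n$ centered at 0 into $N^n$ equal cubes, with centers $z_i$. Take $q_i=c_0N^{-n}$ and $\eta=0$. If $c_0$ is small enough, then $1/2\le\varphi_i\le1$ on the ball inscribed in the $i$th cube. Condition 2 then defines radii $\rho_i$ comparable to $N^{-n/m}$. For large $N$ this is a pattern of precision $CN^{-2/m}$, with
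$$h=n\log N,\qquad\chi=\tfrac nm\log N+O(1).\tag{4}$$

We will twice use the following observation. Suppose $\psi$ is harmonic and $|\psi|\le\varepsilon$ on $B(z,3\ell)$. Multiply $\psi$ by a smooth cutoff that equals 1 on $B(z,3\ell/2)$ and is supported in $B(z,2\ell)$. Taking the Laplacian shows that the product is the potential of a signed measure $\xi$ with
$$|\xi|\le C\varepsilon\ell^{-2}\,\mathbf 1_{\{3\ell/2\le|x-z|\le2\ell\}}\,dx.\tag{5}$$

**Lemma 2.2.** *Given a pattern of precision $\delta$, let $K_i\subset\overline B(z_i,R\rho_i)$ be finite unions of disjoint closed balls with $\operatorname{cap}K_i=\rho_i^m$. Then $K=\bigcup_i K_i$ satisfies*
$$\sum_i|\mu_K(K_i)-q_i|\le C\delta,\qquad c_0/2\le\operatorname{cap}K\le1.$$

**Proof.** Put $\nu=\sum_i v_i\mu_{K_i}$, so that $\nu(K_i)=q_i$. Subtract $v_i\mu_{K_i}$ from the point charge $q_i$ at $z_i$, and let $e_i$ be the sweep of this difference onto $\partial D_i$. The difference has total mass zero and lies in $\overline B(z_i,R\rho_i)$. The Poisson formula therefore gives $\|e_i\|\le C\delta q_i$.

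On $K_i$ we have
$$1-U^{\nu+\eta+\sum_l e_l}=\psi_i,\qquad\text{where }\ \psi_i=\varphi_i-v_i-U^{e_i}.$$
The function $\psi_i$ is harmonic in $D_i$. By Harnack's inequality, $|\psi_i|\le C\delta v_i$ on $B(z_i,3R\rho_i)$. So (5) gives a measure $\xi_i$ with $\|\xi_i\|\le C\delta q_i$ whose potential is $\psi_i$ on $K_i$ and zero on the other $K_l$. Comparing potentials on $K$,
$$\mu_K=\nu+\Big(\eta+\sum_i e_i+\sum_i\xi_i\Big)^K.$$
Thus $\|\mu_K-\nu\|\le C\delta$. Both claims follow, since $K\subset B(0,1)$ and $\delta_*$ is small. □

Now take a sequence of patterns. The $k$th has precision $\delta_k$, size $M_k$, entropy $h_k$ and length $\chi_k$. Put $\delta_0=0$.

**Lemma 2.3.** *There is a Cantor set $E$, the intersection of nested generations of disjoint closed balls, with the following properties. Write $\mu=\mu_E$.*

1. *Generation 0 is the unit ball. A ball $\overline B(z,\ell)$ of generation $k-1$ has one child for each point $z_i$ of the $k$th pattern. The child has center $z+\ell z_i$ and radius between $\ell\rho_i$ and $R\ell\rho_i$.*
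2. *If $x$ lies in a ball $B$ of radius $\ell$ of some generation, then $\mu(B(x,3\ell))=\mu(B)$.*
3. *The proportions $\pi_i$ in which a ball of generation $k-1$ divides its mass among its children satisfy $\sum_i|\pi_i-p_i|\le C(\delta_{k-1}+\delta_k)$ and $\pi_i\le C\rho_i^m$.*

**Proof.** Fix a depth $T$ and let $E_{T+1}=\overline B(0,1)$. For $k=T,\dots,1$, use the $k$th pattern to define
$$E_k=\bigcup_i\big(z_i+\rho_i(\operatorname{cap}E_{k+1})^{-1/m}E_{k+1}\big).$$
By Lemma 2.2 and induction, all these capacities lie in $[c_0/2,1]$.

The set $E_1$ is a union of similar copies of $E_{k+1}$. The corresponding images of the closed unit ball form generation $k$. If one of them has radius $\ell$, the concentric ball of radius $\ell/(R\delta_k)\ge10\ell$ meets no other. This gives properties 1 and 2 at depth $T$.

Write $\mu^T=\mu_{E_1}$. Let $k\ge2$, and let $J$ be the copy of $E_k$ in a ball $\overline B(z,\ell)$ of generation $k-1$. The function $\psi=1-U^{\mu^T|E_1\setminus J}$ is positive and harmonic on $B(z,\ell/(R\delta_{k-1}))$. It equals $U^{\mu^T|J}$ on $J$.

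Apply (5) to $\psi-\psi(z)$, with $\varepsilon=C\delta_{k-1}\psi(z)$. The measure on the right of (5) has constant potential on $J$, of size at most $C\varepsilon$. Its sweep onto $J$ is therefore at most $C\varepsilon\mu_J$. Hence
$$\big|\mu^T|_J-\psi(z)\mu_J\big|\le C\delta_{k-1}\psi(z)\,\mu_J.\tag{6}$$
Property 3 at depth $T$ follows from (6), Lemma 2.2, and the bound $\mu_J(J')\le\operatorname{cap}J'$ for compact $J'\subset J$. For $k=1$, estimate (6) is not needed. We also obtain
$$1-U^{\mu^T}\le\psi\le C\mu^T(J)\,\ell^{-m}\quad\text{on }\partial B(z,2\ell).\tag{7}$$

Let $T\to\infty$ along a subsequence on which every $\operatorname{cap}E_k$ converges and $\mu^T$ converges weakly to some $\mu$. The balls of each generation converge. Since they are isolated from each other, their masses converge too. So properties 1–3 persist, $\mu$ is supported on the limit Cantor set $E$, and $U^\mu\le1$.

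It remains to show that $\mu=\mu_E$. Inequality (7) passes to the limit, and the maximum principle extends it to the inside of the sphere. Thus, for $x\in E$ in a ball $B$ of radius $\ell$,
$$1-U^\mu(x)\le C\mu(B)\ell^{-m}\le CW_\mu(x,3\ell).$$
The right side tends to 0 with $\ell$, because $U^\mu(x)$ is finite. So $U^\mu=1$ on $E$, as required. □

Let $\ell_k(x)$ and $a_k(x)$ be the radius and the mass of the ball of generation $k$ containing $x$. Put
$$t_k=\chi_1+\dots+\chi_k,\qquad f_k=h_1+\dots+h_k.$$
Call the sequence of patterns *tame* if, for all large $k$, either the $k$th pattern is a dust, or $\delta_{k-1}M_k\le1$ and $M_k\le t_k^{1/4}$.

**Lemma 2.4.** *For a tame sequence and $\mu$-almost every $x$,*
$$|\log(1/\ell_k(x))-t_k|+|\log(1/a_k(x))-f_k|\le Ck+o(t_k).$$

**Proof.** Normalize $\mu$ to a probability measure, and consider $X_k=\log(\ell_{k-1}/\ell_k)$ and $Y_k=\log(a_{k-1}/a_k)$ conditionally on generation $k-1$. Let $k$ be large.

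Suppose the $k$th pattern is not a dust. Then $\sum_i|\pi_i-p_i|\le C/M_k$. The entropies of two distributions on at most $2^{M_k}$ points differ by at most $M_k\sum_i|\pi_i-p_i|+1$. Hence the conditional means of $X_k$ and $Y_k$ are $\chi_k+O(1)$ and $h_k+O(1)$. Their conditional variances are $O(M_k^2)=O(t_k^{1/2})$.

For a dust of order $N$ we have $X_k=\chi_k+O(1)$. Also $Y_k\ge h_k-C$, since $\pi_i\le CN^{-n}$. The event $Y_k>h_k+y$ has conditional probability at most $2^{-y}$. So the same estimates for the means hold, and the variances are bounded.

Since $t_k\ge k$, the series $\sum_k t_k^{1/2}/t_k^2$ converges. The $L^2$ martingale convergence theorem and Kronecker's lemma [7] complete the proof. □

Call $d>m$ a *pattern bound* if there is a constant $C_d$ such that every pattern satisfies $h\le d\chi+C_d$.

**Corollary 2.5.** *The number $n-b_n$ is a pattern bound.*

**Proof.** Repeat one pattern forever. This sequence is tame, and the ratios $\ell_{k-1}/\ell_k$ are bounded. By Lemmas 2.3 and 2.4, the harmonic measure of $\mathbb R^n\setminus E$ has lower local dimension at least $(h-C)/(\chi+C)$ almost everywhere. This ratio is therefore at most $n-b_n$. □

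### 2.2 Extracting Patterns

The next lemma replaces a measure by finitely many charges without much increasing $1-U^\mu$. It is essential that this holds in each cube separately, even where $1-U^\mu$ is extremely small. For an open cube $S$ of side $\ell$, let $S^\alpha$ be the set of its points at distance at least $\alpha\ell$ from $\partial S$.

**Lemma 2.6.** *Let $\mu$ be a compactly supported measure with $\|\mu\|\le1$ and $u=1-U^\mu\ge0$. Let $\mathcal S$ be a finite family of disjoint open cubes, and let $\alpha>0$ be small. There are points $z_i$, radii $\rho_i$, charges $q_i$ and a signed measure $\eta$ with the following properties, where $\varphi_i$ and $v_i$ are defined as for patterns.*

1. *Each $S\in\mathcal S$ contains at most $\alpha^{-C}$ of the points, with total charge $(1-\alpha)\mu(S^\alpha)$.*
2. *The balls $B(z_i,\rho_i/\alpha)$ are disjoint, lie in the cubes and are $|\eta|$-null. The function $\varphi_i$ is positive on the $i$th ball.*
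3. *$q_i=v_i\rho_i^m$, and $v_i\le2\sup_Su$ if $z_i\in S$.*
4. *$\|\eta\|\le\mu\big(\mathbb R^n\setminus\bigcup_S S^\alpha\big)+2\alpha$.*

**Proof.** Discard the cubes with $\mu(S^\alpha)=0$. Dilating by $t$ and multiplying masses by $t^m$ preserves potentials, so in estimates concerning one cube $S$ we may assume that its side is 1.

Let $g$ be the Green function of $S$. Harnack chains, the maximum principle and interior gradient estimates give, for $x,y\in S^{\alpha/2}$,
$$g(x,y)\ge\alpha^{C},\qquad 0\le|x-y|^{-m}-g(x,y)\le\alpha^{-C},\qquad|\nabla_yg(x,y)|\le C|x-y|^{1-n}+\alpha^{-C}.\tag{8}$$

Put $a=\mu(S^\alpha)$. Let $\sigma$ be the convolution of $\mu|_{S^\alpha}$ with the uniform distribution on $B(0,\alpha/4)$. Its density is at most $Ca\alpha^{-n}$. It has the same sweep onto $\partial S$ as $\mu|_{S^\alpha}$, and $G_S\sigma\le G_S(\mu|_S)$ by superharmonicity.

Divide $S$ into cubes of side $\varepsilon$, where $\varepsilon$ is comparable to a sufficiently large fixed power of $\alpha$. For each of these cubes $I$ with $\sigma(I)>0$, put the charge $q_i=(1-\alpha)\sigma(I)$ at its center $z_i$. Call the resulting measure $\nu_S$. This gives property 1. Define
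$$\eta=\mu|_{\mathbb R^n\setminus\bigcup S}+\sum_S(\mu|_S-\nu_S)^{\partial S}.$$
Moving a unit charge a distance $O(\varepsilon)$ within $S^{\alpha/2}$ changes its sweep by $O(\varepsilon/\alpha)$ in total variation, by the gradient estimate for bounded harmonic functions. So the term belonging to $S$ has norm at most $\mu(S\setminus S^\alpha)+\alpha a+Ca\varepsilon/\alpha$. This gives property 4.

The function $H=u+G_S(\mu|_S)$ is the least harmonic majorant of $u$ in $S$. Hence $G_S\sigma\le H\le\sup_Su$. The changes made in other cubes do not affect the potential in $S$. Therefore, for $x,z_i\in S$,
$$\varphi_i(x)=H(x)-\sum_{z_l\in S,\ l\ne i}q_l\,g(x,z_l)+q_i\big(|x-z_i|^{-m}-g(x,z_i)\big).\tag{9}$$

Let $|x-z_i|<\varepsilon/2$. The sum in (9) differs from $(1-\alpha)G_S\sigma(x)$ by at most $a\alpha^{-C}\varepsilon$. Indeed, the cubes within distance $O(\varepsilon)$ of $x$ contribute at most $a\alpha^{-C}\varepsilon^2$ to either quantity, and on the other cubes we integrate the gradient bound in (8). By the choice of $\varepsilon$,
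$$\varphi_i(x)\ge\alpha\,G_S\sigma(x)-a\alpha^{-C}\varepsilon\ge a\alpha^{C'},$$
where $C'$ does not depend on $\varepsilon$.

The last term of (9) is at most $a\alpha^{-C}\varepsilon^n\le H(x)$, so $v_i\le2\sup_Su$. Finally, define $\rho_i$ by $q_i=v_i\rho_i^m$. Then $\rho_i^m\le\alpha^{-C}\varepsilon^{m+2}$, and so $\rho_i/\alpha\le\varepsilon/2$. This gives properties 2 and 3. □

For the rest of this subsection, fix a pattern bound $d$ and put $\theta=1-m/d$. Since $\log(1/v_i)=\log(1/q_i)-m\log(1/\rho_i)$, every pattern satisfies
$$\sum_iq_i\log(1/v_i)\le\theta\sum_iq_i\log(1/q_i)+C.\tag{10}$$

Fix also a finite measure $\mu$ satisfying (3), and put $u=1-U^\mu$. Let $\Sigma_k$ be the set of points within $k^{-8}2^{-k}$ of the boundary of a cube of level $k$. The average of $\mu(\Sigma_k)$ over translates of the dyadic grid is $O(k^{-8})$. So we may fix a translate for which $\mu(\Sigma_k)\le k^{-6}$ for all large $k$.

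Write $k^+=k+\lceil k^{2/3}\rceil$. Call a cube $Q$ of level $k$ *thin* if
$$\mu\big(3Q\cap(\Sigma_k\cup\Sigma_{k^+})\big)\le k^{-2}\mu(Q).$$
The other cubes of level $k$ have total mass $O(k^{-4})$. Hence, for almost every $x$, the cube $Q_k(x)$ is thin for all large $k$.

Let $B_Q$ be the closed ball concentric with $Q$ of radius $8\sqrt n\,2^{-k}$. When $\mu(Q)>0$, define
$$Z(Q)=\sup_{B_Q}u,\qquad F(Q)=\log\frac{\mu(Q)^\theta}{Z(Q)}.$$
The quantity $Z$ does not increase on passing to subcubes. For $x\in Q$ with $u(x)=0$, estimate (2) gives
$$c\,2^{km}\mu(Q)\le c'\,W_\mu(x,2\sqrt n\,2^{-k})\le Z(Q)\le C\,W_\mu(x,18\sqrt n\,2^{-k}).\tag{11}$$
Call $Q$ *active* if $\mu(Q)>0$, $Q$ is thin, $k$ exceeds a sufficiently large constant, and
$$Z(Q)\le k^{1/3}\,2^{km}\mu(Q).$$

**Lemma 2.7.** *Let $Q$ be active of level $k$. Choose a subcube $S$ of level $k^+$ with probability $\mu(S)/\mu(Q)$. Then*
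$$\mathbb E[F(S)-F(Q)]\le Ck^{1/3}\log k,\qquad \mathbb E\big[(F(S)-F(Q))^2\big]\le Ck^{4/3}.$$

**Proof.** Change coordinates by a similarity so that $B_Q=\overline B(0,1/2)$. Then $3Q\subset B(0,1/8)$. Put $\psi(x)=1-(8|x|)^{-m}$ and define
$$u'=\max\{u/(2Z(Q)),\,\psi\}\ \text{ on }B_Q,\qquad u'=\psi\ \text{ elsewhere}.$$
Since $\psi\ge3/4$ on $\partial B_Q$, the function $u'$ is subharmonic. It is nonnegative, and equals $1-U^{\mu'}$ for a measure $\mu'$ on $B_Q$ of mass $8^{-m}$. On $B(0,1/8)$ we have $u'=u/(2Z(Q))$, so there $\mu'$ is a constant multiple of $\mu$.

For the subcubes $S$ of level $k^+$ and positive mass, write $a_S=\mu'(S)$ and $\zeta_S=Z(S)/Z(Q)$. Activity and (11) give
$$ck^{-1/3}\le\mu'(Q)\le8^{-m},\qquad c\,a_S\le\zeta_S\le1.\tag{12}$$

Apply Lemma 2.6 to $\mu'$ with $\alpha=(2k)^{-8}/\sqrt n$ and two kinds of cubes. The *fine* cubes are the interiors of the cubes $S$. The *coarse* cubes come from a grid whose side is $\alpha$ times that of $Q$: we take those that meet $B_Q$ and miss $\overline Q$. By averaging over translates of this grid, we may assume that the points within relative distance $\alpha$ of its faces have $\mu'$-mass at most $C\alpha$. Since $Q$ is thin, the mass outside all the cores $S^\alpha$ is then at most $2k^{-2}$.

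We obtain $N\le2^{n(k^+-k)}k^C$ charges. Transfer those smaller than $k^{-2}/N$ into $\eta$, which does not change the remaining $\varphi_i$. The result is a pattern of precision $4k^{-2}$. Indeed, its size is $O(k^{2/3})$ and its total charge is at least $8^{-m}-4k^{-2}\ge c_0$.

Let $q_S\le a_S$ be the charge remaining in a fine cube $S$. We have $v_i\le\zeta_S$ in $S$, and $v_i\le2$ in the coarse cubes. Each fine cube holds at most $k^C$ charges, and so do all the coarse cubes together. Since $t\log(1/t)$ increases on $[0,1/8]$, inequality (10) gives
$$\sum_Sq_S\log(1/\zeta_S)\le\theta\sum_Sa_S\log(1/a_S)+C\log k.$$

The differences $e_S=a_S-q_S$ have sum at most $4k^{-2}$, and there are $2^{O(k^{2/3})}$ of them. By (12),
$$\sum_S e_S\log(1/\zeta_S)\le\sum_S e_S\log(C/e_S)\le C.$$
Consequently
$$\sum_Sa_S\big(\log(1/\zeta_S)-\theta\log(1/a_S)\big)\le C\log k.$$
Now
$$F(S)-F(Q)=\log(1/\zeta_S)-\theta\log(1/a_S)+\theta\log(1/\mu'(Q)).$$
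Dividing the preceding inequality by $\mu'(Q)$ and using (12) proves the first claim.

Also by (12), $|F(S)-F(Q)|\le 2\log(\mu(Q)/\mu(S))+C\log k$. A distribution on $N'$ points satisfies $\sum\pi\log^2(1/\pi)\le C(1+\log N')^2$, which proves the second claim. □

We now add up these estimates along the scales. The scales that are not active can be skipped, because the potential hardly decays there.

**Theorem 2.8.** *Let $d$ be a pattern bound, and let $\omega$ be the harmonic measure of any domain in $\mathbb R^n$. For $\omega$-almost every $x$,*
$$\limsup_{r\to0}\frac{\log W_\omega(x,r)}{\log r}\le d-m.$$

**Proof.** It suffices to treat the measure $\mu$ in (3). For a typical point $x$, write $Q_k=Q_k(x)$ and
$$w_k=W_\mu(x,36\sqrt n\,2^{-k}),\qquad R_k=\frac{\mu(B(x,36\sqrt n\,2^{-k}))}{\mu(Q_k)}.$$
From (11) and the definition of $W$,
$$w_k-w_{k+1}\le CR_k2^{km}\mu(Q_k),\qquad cZ(Q_k)\le w_{k+1}\le w_k\le CR_kZ(Q_k).\tag{13}$$
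By Lemma 1.1, almost every $x$ satisfies $\sum_k R_kk^{-4/3}<\infty$, and $R_k\le k^3$ for large $k$. In particular, $\log w_k=\log Z(Q_k)+O(\log k)$.

We first show that, almost everywhere,
$$F(Q_T)\le o(T).\tag{14}$$
Let $k_1$ be the first level at which $Q_k$ is active, and let $k_{j+1}$ be the first such level that is at least $k_j^+$. These are stopping times, possibly infinite, and $k_j\ge cj^3$. Call the intervals $[k_j,k_j^+)$ *windows*.

Let $\Delta_j$ be the increment of $F$ across the $j$th window, and let $\Delta_j'$ be $\Delta_j$ minus its conditional mean at time $k_j$. Both are taken to be 0 if $k_j=\infty$. By Lemma 2.7, the martingale differences $\Delta'_j/k_j$ have second moments $O(j^{-2})$. So $\sum_j\Delta_j'/k_j$ converges almost everywhere. Kronecker's lemma and the bound on the conditional means give
$$\sum_{k_j\le T}\Delta_j\le o(T)+CT^{2/3}\log T=o(T).$$

At a large level $k$ outside the windows, $Q_k$ is thin but not active. Then (13) gives
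$$\log(w_k/w_{k+1})\le CR_kk^{-1/3}.$$
By Kronecker's lemma, the sum of these bounds over $k\le T$ is $o(T)$. Across a gap between windows, $F$ increases by at most the increase of $\log(1/Z)$. There are $O(T^{1/3})$ gaps below $T$, and replacing $Z$ by $w$ costs $O(\log T)$ in each. This proves (14) when $T$ lies outside the windows or at the right endpoint of one.

If $k_j\le T<k_j^+$, then
$$F(Q_T)\le F(Q_{k_j^+})+\log\frac{\mu(Q_T)}{\mu(Q_{k_j^+})}.$$
The last term is $O(T^{2/3})$ by Lemma 1.1. So (14) holds for all $T$.

Suppose now that the conclusion fails at a point satisfying (14). Then $\liminf_k2^{\beta k}w_k=0$ for some $\beta>d-m$. Considering the successive record minima of this sequence, we find infinitely many $k$ with
$$w_{k+1}\le2^{-\beta}w_k\qquad\text{and}\qquad w_{k+1}\le2^{-\beta k}.$$
For such $k$, (13) gives $Z(Q_k)\le Ck^32^{km}\mu(Q_k)$. Together with (14),
$$Z(Q_k)\ge\mu(Q_k)^\theta\,2^{-o(k)}\ge Z(Q_k)^\theta\,2^{-\theta mk-o(k)}.$$
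Since $\theta m/(1-\theta)=d-m$, this means $Z(Q_k)\ge2^{-(d-m)k-o(k)}$. That contradicts $Z(Q_k)\le Cw_{k+1}\le C2^{-\beta k}$. □

### 2.3 Hausdorff Dimension versus Packing Dimension

We can now prove the main inequality. A scale at which $\omega$ is very spread out forces $W_\omega$ to be small at a certain coarser scale, and Theorem 2.8 limits how small it can be.

**Theorem 2.9.** *Let $\omega$ be the harmonic measure of a domain in $\mathbb R^n$, $n\ge3$. For $\omega$-almost every $x$, the numbers $s=\underline d(\omega,x)$ and $p=\overline d(\omega,x)$ satisfy*
$$n-2\le s\le p\le P_n(s).$$

**Proof.** We have $s\ge m$ because $U^\omega(x)$ is finite, and $p\le n$ by (1). Put $\kappa=p(1-m/s)$. The inequality $p\le P_n(s)$ is equivalent to
$$b_n\kappa\le(2-b_n)(n-p).\tag{15}$$
This is clear if $s=m$, so assume $s>m$.

Put $f(l)=-\log\omega(B(x,2^{-l}))$ and $g(l)=f(l)-ml$. Let $T\to\infty$ along a sequence on which $f(T)/T\to p$.

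For $l\ge T$ we have $f(l)\ge f(T)$ and $l\le f(l)/(s-o(1))$. Hence $g(l)\ge(\kappa-o(1))T$.

For $l\le T$, estimate (1) gives $f(l)\ge f(T)-n(T-l)-o(T)$. Hence $g(l)\ge2l-(n-p)T-o(T)$.

It follows that $g(l)\ge(\kappa-o(1))T$ for every $l\ge l_0=\lceil(n-p+\kappa)T/2\rceil$. Also $g(l)\ge(s-m)l/2$ for all large $l$. Therefore
$$W_\omega(x,2^{-l_0})\le C\sum_{l\ge l_0}2^{-g(l)}\le2^{-(\kappa-o(1))T}.$$
By Corollary 2.5, Theorem 2.8 applies with $d-m=2-b_n$. It gives $\kappa\le(2-b_n)(n-p+\kappa)/2$, which is (15). □

**Corollary 2.10.** *If $\underline d(\omega,x)\ge s>n-2$ for $\omega$-almost every $x$, then $\dim_{\rm P}\omega\le P_n(s)<n$.*

Combining Theorem 2.8 and Corollary 2.5 with the spherical mean formula behind (2) gives a lower bound for the Green function $G_\Omega$.

**Corollary 2.11.** *For $\omega$-almost every $x$ and every $\varepsilon>0$, all sufficiently small $r$ satisfy*
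$$\sup_{y\in\Omega\cap B(x,r)}G_\Omega(x_0,y)\ge r^{2-b_n+\varepsilon}.$$

A domain satisfies the *capacity density condition* if $\operatorname{cap}(\overline B(x,r)\setminus\Omega)/r^{n-2}$ is bounded below by a positive constant for $x\in\partial\Omega$ and small $r$. A weaker, pointwise condition is enough for the full drop.

**Corollary 2.12.** *We have $\overline d(\omega,x)\le n-b_n$ at $\omega$-almost every $x$ for which $\operatorname{cap}(\overline B(x,r)\setminus\Omega)\ge r^{n-2+o(1)}$. In particular, the capacity density condition implies $\dim_{\rm P}\omega\le n-b_n$.*

**Proof.** Let $K=\overline B(x,r)\setminus\Omega$ and $\nu=\omega|_{B(x,2r)}$, and take $u$ as in (2), with $u(x)=0$. The function $u+U^\nu$ is nonnegative and harmonic on $B(x,2r)$, with value $W_\omega(x,2r)$ at $x$. By Harnack's inequality, $U^\nu\ge cW_\omega(x,2r)$ on $K$ outside a polar set. Integrating against $\mu_K$ gives
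$$\omega(B(x,2r))\ge c\,W_\omega(x,2r)\operatorname{cap}K.$$
Now apply Theorem 2.8 with $d=n-b_n$. □

## 3 Nonexistence of a Universal Packing Dimension Drop

The Cantor sets of Section 2.1 show that Theorem 2.9 cannot be improved. We first describe their harmonic measure at all scales.

Given a sequence of patterns, define its *profile* $\Phi$ to be the following continuous function, with $\Phi(0)=0$ and $\Phi(t_k)=f_k$. If the $k$th pattern is not a dust, $\Phi$ is linear on $[t_{k-1},t_k]$. If it is a dust of order $N$, then $\Phi$ has slope $n$ on $[t_{k-1},t_{k-1}+\log N]$ and is constant on the rest of $[t_{k-1},t_k]$.

**Lemma 3.1.** *Suppose the sequence is tame and $\chi_k\to\infty$. For $\mu_E$-almost every $x$,*
$$-\log\mu_E(B(x,2^{-t}))=\Phi(t)+o(t).$$

**Proof.** The profile is Lipschitz, by Corollary 2.5, and $k=o(t_k)$. So Lemmas 2.3 and 2.4 give the claim at the radii $3\ell_k(x)$. If the $k$th pattern is not a dust, then $h_k$ and $\chi_k$ are $o(t_k)$, and monotonicity handles the intermediate radii.

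Suppose the $k$th pattern is a dust of order $N$. Let $r=3\ell_{k-1}2^{-y}\ge3\ell_k$, with $y\ge0$. The ball $B(x,r)$ meets at most $C\max(1,N2^{-y})^n$ balls of generation $k$. Each has mass at most $Ca_{k-1}N^{-n}$. Thus
$$\mu_E(B(x,r))\le Ca_{k-1}2^{-n\min(y,\log N)}.$$
The reverse inequality holds up to a factor $r^{o(1)}$. For $y\le\log N$ this follows from (1). For $y\ge\log N$ it follows from $\mu_E(B(x,r))\ge a_k$ and Lemma 2.4, since then $t_k=O(\log(1/r))$. □

So the local dimensions are almost everywhere $\liminf\Phi(t)/t$ and $\limsup\Phi(t)/t$. The ratio $\Phi(t)/t$ is monotone on each linear piece, so only the corners matter.

Suppose the ratio is $\sigma$ at a large time $t$, and we append a dust with $\log N=\lambda t+O(1)$. By (4), and up to $o(1)$, the ratio passes through the two values
$$\frac{\sigma+n\lambda}{1+\lambda}\qquad\text{and then}\qquad\frac{\sigma+n\lambda}{1+n\lambda/m}.\tag{16}$$

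**Theorem 3.2.** *For every $n\ge3$ there is a Cantor set $E\subset\mathbb R^n$ such that the harmonic measure $\omega$ of $\mathbb R^n\setminus E$ has lower local dimension $n-2$ and upper local dimension $n$ almost everywhere. In particular, $\dim_{\rm P}\omega=n$.*

**Proof.** Use only dusts, of orders $N_k$ with $\log N_k/t_{k-1}\to\infty$. By (4), $f_k/t_k\to m$. By (16), the intermediate peaks of $\Phi(t)/t$ tend to $n$. Apply Lemma 3.1. □

For the other pairs we need nearly extremal patterns. Theorem 2.8 supplies them.

**Lemma 3.3.** *There is a sequence of patterns with $\chi\to\infty$ and $h/\chi\to n-b_n$.*

**Proof.** Let $m<d<d'<n-b_n$. By the definition of $b_n$, some harmonic measure has lower local dimension greater than $d'$ on a set of positive measure. At these points $W_\omega(x,r)=O(r^{d'-m})$. By Theorem 2.8, $d$ is not a pattern bound.

So $h-d\chi$ is unbounded above over all patterns. On the other hand, $h\le(n-b_n)\chi+C$ by Corollary 2.5. Let $d$ tend to $n-b_n$. □

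**Theorem 3.4.** *Let $n\ge3$ and $n-2\le s\le p\le P_n(s)$. There is a Cantor set $E\subset\mathbb R^n$ such that the harmonic measure $\omega$ of $\mathbb R^n\setminus E$ satisfies $\underline d(\omega,x)=s$ and $\overline d(\omega,x)=p$ for $\omega$-almost every $x$.*

**Proof.** The hypothesis implies $s\le n-b_n$. Let $\mathcal P_j$ be the patterns of Lemma 3.3. Choose dusts $\mathcal D_j$ of orders tending to infinity, such that the precision of $\mathcal D_j$ is at most the reciprocal of the size of $\mathcal P_j$.

The $j$th *flat block* is $\mathcal D_j$ alone. The $j$th *steep block* is $\mathcal D_j$ followed by many copies of $\mathcal P_j$. We take enough copies that the ratio of total entropy to total length tends to $n-b_n$ as $j\to\infty$. For flat blocks this ratio tends to $m$.

When the sequence built so far has length $t$, we use blocks of index $j(t)$. Here $j(t)\to\infty$ so slowly that, for large $t$, the length of the block and the sizes of its patterns are at most $t^{1/4}$. Any sequence made of such blocks, and of further dusts with orders tending to infinity, is tame and has $\chi_k\to\infty$. So Lemma 3.1 applies, and it remains to arrange the profile.

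*Case 1: $s=p$.* Append a steep block when $\Phi(t)<st$, and a flat block otherwise. Since $m\le s\le n-b_n$ and the blocks have length $o(t)$, we get $\Phi(t)/t\to s$.

*Case 2: $s=m<p$.* The value $p=n$ is Theorem 3.2. For $p<n$, use only dusts, with $\log N_k/t_{k-1}\to(p-m)/(n-p)$. Then $f_k/t_k\to m$, and by (16) the peaks tend to $p$.

*Case 3: $m<s<p$.* Put
$$\lambda=\frac{p-s}{ns/m-p}>0,\qquad\sigma=p-(n-p)\lambda.$$
The two values in (16) are then $p$ and $s$, and $s<\sigma\le p$. With $\kappa=p(1-m/s)$ we have
$$(1+\lambda)\kappa=\sigma-m,\qquad(1+\lambda)(n-p)=n-\sigma.$$
So the hypothesis, in the form (15), says exactly that $\sigma\le n-b_n$.

Proceed in rounds. In round $i$, append steep blocks until $\Phi(t)/t\ge\sigma-1/i$. This eventually happens because $\sigma\le n-b_n$. Then append one dust with $\log N=\lambda t+O(1)$.

A single block changes the ratio by $o(1)$. The second expression in (16), as a function of the incoming ratio, is an increasing contraction that sends $\sigma$ to $s<\sigma$. Hence the ratio just before the last dust of each round tends to $\sigma$. By (16), it then rises to $p+o(1)$ and falls to $s+o(1)$. During the steep blocks it stays between $s-o(1)$ and $\sigma+o(1)$. Its lower and upper limits are therefore $s$ and $p$. □

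Taking $s=p=n-b_n$ gives the last result. By (2), the same example shows that the exponent in Corollary 2.11 is optimal.

**Corollary 3.5.** *For every $n\ge3$, the supremum defining Bourgain's constant is attained. There is a Cantor set whose complement has harmonic measure of exact dimension $n-b_n$.*
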